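# Planar Length-Constrained Minimum Spanning Trees Without Length Slack

Claude

*Autonomous unpublished manuscript*

## Abstract

The input to length-constrained minimum spanning tree (MST) is an $n$-node graph with a root $r$, edge weights, integer edge lengths and a bound $h$. The goal is a lightest spanning tree that reaches every node from $r$ within length $h$.

We give a $(1+\epsilon)$-approximation for planar graphs that obeys the length constraint exactly. It runs in time $2^{O(\log^9(nh)/\epsilon^2)}$, so it is a quasi-polynomial time approximation scheme whenever $h$ is quasi-polynomial in $n$. It also applies to Steiner trees and to directed planar graphs. The published algorithms for planar graphs lose at least a logarithmic factor in weight and also violate the length constraint. Our main tool is a cheap planar separator whose nodes are all reached at least as early as any light path could reach them.

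## 1 Introduction

A minimum spanning tree is the cheapest way to connect a network, but it may route messages over very long paths. **Length-constrained MST** rules this out. We are given a graph $G=(V,E)$, a root $r$, weights $w:E\to\mathbb Z_{\ge0}$, lengths $l:E\to\mathbb Z_{\ge 0}$ and an integer $h\geq 1$. We must find a spanning tree of minimum weight in which every node is within length $h$ of $r$. When all lengths are $1$, this is **hop-constrained MST**.

In general graphs the problem is essentially equivalent to directed Steiner tree [HH25]. The best known polynomial-time approximation is $O(n^\epsilon)$ [CCC+99]. Most work therefore allows **length slack** $\sigma>1$: the output may have depth $\sigma h$, but it is compared with the best tree of depth $h$. For example, an $O(\log n)$-approximation is possible with slack $O(\log n)$ [MRS+98].

Hershkowitz and Huang [HH25] showed that planar graphs allow much smaller slack. They gave an $O(\log^{1+\epsilon}n)$-approximation with slack $1+\epsilon$. In quasi-polynomial time they obtained an $O(\log n)$-approximation with slack $1+o(1)$. Subsequent work extended polylogarithmic guarantees to directed and multicommodity problems [CJ26, HHJK26].

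Each of these algorithms reroutes the optimal solution through a separator, and rerouting makes paths longer. We know of no published algorithm that benefits from planarity when $h$ must be met exactly. This raises the question we study.

> *Is length slack needed in planar graphs? How close to optimal can we get without it?*

### 1.1 Our Contributions

We show that in quasi-polynomial time, neither the slack nor the logarithmic loss is needed.

> **Theorem 1.1.** For every $\epsilon\in(0,1)$, there is a deterministic $(1+\epsilon)$-approximation for length-constrained MST in planar graphs with length slack $1$, running in time $2^{O(\log^9(nh)/\epsilon^2)}$.

In particular, planar hop-constrained MST has a quasi-polynomial time approximation scheme. It is therefore not APX-hard unless $\mathsf{NP}\subseteq\mathsf{DTIME}(2^{\operatorname{poly}(\log n)})$. In general graphs, by contrast, length-constrained MST is $\log^{2-\epsilon}n$-hard to approximate with any slack below $2$ [HH25].

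We prove a more general statement. In **length-constrained directed Steiner tree** the graph is directed and each terminal $t$ has an integer deadline $h_t\le h$. A solution must contain an $r$-$t$ path of length at most $h_t$ for every $t$.

> **Theorem 1.2.** For every $\epsilon\in(0,1)$, there is a deterministic $(1+\epsilon)$-approximation for length-constrained directed Steiner tree in planar digraphs that meets every deadline exactly and runs in time $2^{O(\log^9(nh)/\epsilon^2)}$.

Appendix A gives three variants:

- For arbitrarily large $h$, the same scheme runs in quasi-polynomial time with slack $1+2^{-\operatorname{poly}(\log n)}$.
- The scheme handles an exact bound on the diameter in place of the depth.
- In polynomial time, our separators give an $O(\log n\log\log n)$-approximation in planar digraphs with slack $1+\delta$, for any constant $\delta>0$.

We do not obtain a constant approximation in polynomial time, nor a slack-free scheme for exponentially large $h$.

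### 1.2 Overview and Intuition

We think of lengths as travel times.

**Algorithm High-Level.** We buy a separator, recurse on the remaining components, and let each component start from the separator for free. The recursion has depth $O(\log n)$. We therefore need two properties:

- The separator costs only $O(\epsilon/\log n)\cdot\mathrm{OPT}$.
- Wherever the optimal tree touches the separator, we arrive no later than it does.

**Why Shortcuts to a Fixed Separator Don't Suffice.** The algorithms of [HH25, HHJK26] first fix a separator path and then buy shortcuts to it. The optimal tree may cross this path with many branches, each slightly further ahead of the path than the previous one. If a delay of $\delta h$ is acceptable, about $1/\delta$ shortcuts suffice. If no delay is acceptable, every crossing may need its own. We instead choose the separator and the shortcuts together.

**Punctual Paths.** Let $\varphi(x)$ be the earliest time at which $x$ can be reached by a path of weight at most $\beta$. We show that every node is the end of a path on which *every* node $x$ is reached by time $\varphi(x)$. The path and its shortcuts have total weight $O(\beta\log h)$.

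To see why, price weight at $\mu$ units of time per $\beta$ units of weight. A path that is optimal at this price is late by at most $\mu$ everywhere. Now halve the price. If the optimal path to some node $y$ then becomes heavy, that heavy path has gained about $\mu$ time. This head start cancels the lateness on the entire part after $y$. The part before $y$ can be replaced by a light path that is optimal at price $\mu/2$, and we repeat. After $O(\log h)$ halvings the lateness is below $1$, and hence zero.

**Punctual Separators.** If paths may start at any of $p$ sources, then $O(\sqrt p\log n)$ punctual paths form a balanced separator. Punctual paths may cross each other, so we first untangle them into a forest. We then apply a Voronoi-type separator to that forest.

**Portals.** We guess $s=\operatorname{poly}(\log(nh)/\epsilon)$ edges of the optimal tree, together with the times at which it uses them, and turn them into sources. Every node of the optimal tree is then within weight $\beta\approx\mathrm{OPT}/s$ of a source. A punctual separator is never later than the optimal tree. Up to logarithmic factors it costs $\sqrt s\,\beta\approx\mathrm{OPT}/\sqrt s$.

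### 1.3 Additional Related Work

**Prior Work on Length-Constrained MST.** The table lists the closest published results. In the rows with slack $1$, running times assume that $h$ is polynomial in $n$.

| Approximation | Length Slack | Running Time | Graph Class | Citation |
|---|---|---|---|---|
| $O(n^\epsilon)$ | $1$ | polynomial | directed | [CCC+99] |
| $O(\log^2n/\log\log n)$ | $1$ | quasi-polynomial | directed | [GLL19] |
| $O(\log^{1+\epsilon}n)$ | $1+\epsilon$ | polynomial | planar | [HH25] |
| $O(\log n)$ | $1+o(1)$ | quasi-polynomial | planar | [HH25] |
| $O(\log n)$ | $O(\log n)$ | polynomial | planar directed | [CJ26] |
| $O(\log^2n/\epsilon)$ | $1+\epsilon$ | polynomial | planar directed | [HHJK26] |
| $1+\epsilon$ | $1$ | quasi-polynomial | planar directed | **This work** |

**Separators in Approximation Algorithms.** Buying and contracting path separators [LT79, Tho04] is the approach of Friggstad and Mousavi [FM23] to planar directed Steiner tree. Guessing a separator defined by the optimal solution is a standard route to quasi-polynomial schemes [AW13, PvLW18]. Lemma 4.2 is a form of the Voronoi separators of Marx and Pilipczuk [MP15]. The random ordering in Lemma 4.1 is analyzed like least-element lists [Coh97].

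**Mixing Weights and Lengths.** Linear combinations of weight and length go back at least to [HZ80]. They are used for network design in [MMP08, HHZ21, HH25]. The closest earlier idea to Section 3 is in [HHJK26], where shortcuts to a fixed separator are chosen greedily under such a mixture. What is new here is rerouting the path as the price halves, which removes the delay entirely.

## 2 Preliminaries

**Graphs.** Logarithms are base $2$. The input digraph is simple and has $n\geq 2$ nodes, so it has at most $6n$ edges. Components of digraphs are weak components. Running times omit a factor polynomial in the bit length of the weights.

**Instances.** An *instance* $I$ consists of:

- a planar digraph, possibly with parallel edges, with nonnegative weights $w$ and *positive* integer lengths $l$;
- a set $S$ of *sources*, which have no incoming edges;
- a *deadline* $D(v)\in\{0,\dots,h\}\cup\{\infty\}$ for every other node $v$.

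Its size $|I|\le n$ is the number of non-source nodes. A *path to $v$* is a directed path from some source to $v$. For a node $y$ on a path $P$, we write $P_y$ for the prefix ending at $y$.

For an edge set $F$, let $d_F(v)$ be the minimum length of a path to $v$ in $F$. The set $F$ is *feasible* if $d_F(v)\le D(v)$ for every non-source $v$. We let $\mathrm{OPT}(I)$ be the minimum weight of a feasible set. Edges of derived instances are identified with the edges they come from.

**Positive Lengths.** To turn the input of Theorem 1.2 into an instance, delete the edges entering $r$ and set $S=\{r\}$. Replace each length $l(e)$ by $nl(e)+1$ and each deadline $h_t$ by $nh_t+n-1$. A path has at most $n-1$ edges, so the same paths meet their deadlines. From now on $h$ denotes the new bound $nh+n-1$.

**Treewidth.** We use two standard facts; see [Bod98].

- A planar graph on $t$ nodes has treewidth $O(\sqrt t)$.
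- A node-weighted graph of treewidth $t$ has a set of at most $t+1$ nodes whose deletion leaves components with at most half the total weight each.

## 3 Punctual Paths

In this section we construct the paths that make up our separators. Planarity plays no role here.

**Definition 3.1 (Bounded Instance).** For $\beta>0$, an instance is *$\beta$-bounded* if every edge has length at most $h$, and every node has a path to it of weight at most $\beta$ and length at most $h$. We let $\varphi(v)\le h$ be the minimum length of a path to $v$ of weight at most $\beta$.

**Definition 3.2 (Punctual Path).** A *punctual path to $v$* is a pair $(C,B)$, where $C$ is a path to $v$ and $B\supseteq E(C)$ is an edge set, such that $d_B(x)\le\varphi(x)$ for every node $x$ of $C$. Its weight is $w(B)$.

Fix a $\beta$-bounded instance for the rest of this section.

**Definition 3.3 (Light and Heavy Nodes).** For $\mu>0$, let
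$$\operatorname{mix}_\mu(P)=l(P)+\mu\cdot\frac{w(P)}{\beta}.$$
For each node $x$, fix a path $M_\mu(x)$ that minimizes $\operatorname{mix}_\mu$ among all paths to $x$ of weight at most $3\beta$. We call $x$ *$\mu$-light* if $w(M_\mu(x))\le2\beta$, and *$\mu$-heavy* otherwise.

Sources are always light. We first show that the path to a light node is late by at most $\mu$.

**Lemma 3.4 (Light Paths Are Almost Punctual).** Let $x$ be $\mu$-light and let $P=M_\mu(x)$. Every node $z$ of $P$ satisfies $\operatorname{mix}_\mu(P_z)\le\varphi(z)+\mu$.

*Proof.* Let $Z$ be a path to $z$ of weight at most $\beta$ and length $\varphi(z)$. Following $Z$ and then the part of $P$ after $z$ gives a walk to $x$ of weight at most $3\beta$. This walk contains a path to $x$ whose weight and length are no larger. By the choice of $P$, we get $\operatorname{mix}_\mu(P_z)\le\operatorname{mix}_\mu(Z)\le\varphi(z)+\mu$. ∎

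Next, a single heavy node removes the lateness at all later nodes.

**Lemma 3.5 (Head Start).** Let $x$ be $\mu$-light and let $P=M_\mu(x)$. Suppose a node $y$ of $P$ is $(\mu/2)$-heavy, and let $Q=M_{\mu/2}(y)$. Then $d_{P\cup Q}(z)\le\varphi(z)$ for every node $z$ of $P$ at or after $y$.

*Proof.* We have
$$l(Q)+\mu\;<\;\operatorname{mix}_{\mu/2}(Q)\;\le\;\operatorname{mix}_{\mu/2}(P_y)\;\le\; l(P_y)+\mu\cdot\frac{w(P_z)}{\beta}.$$
The first inequality holds because $w(Q)>2\beta$. The second holds because $P_y$ is a path to $y$ of weight at most $3\beta$. The third holds because $w(P_y)\le w(P_z)$.

Let $\lambda=l(P_z)-l(P_y)$ be the length of $P$ from $y$ to $z$. Adding $\lambda$ to both sides and applying Lemma 3.4 gives
$$l(Q)+\lambda+\mu\;<\;\operatorname{mix}_\mu(P_z)\;\le\;\varphi(z)+\mu .$$
Since $d_{P\cup Q}(z)\le l(Q)+\lambda$, the lemma follows. ∎

**Lemma 3.6 (Punctual Path Existence and Algorithm).** For every node $v$, one can compute a punctual path $(C_v,B_v)$ to $v$ of weight at most $5\beta(\log h+2)$ in time $\operatorname{poly}(n,h)$.

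*Proof.* Let $\mu_j=h/2^j$ and $J=\lfloor\log h\rfloor+1$, so that $\mu_J<1$. We prove the following by downward induction on $j$:

> Every $\mu_j$-light node $x$ has a punctual path of weight at most $(2+5(J-j))\beta$.

Let $P=M_{\mu_j}(x)$.

Suppose $j=J$. Lemma 3.4 gives $l(P_z)<\varphi(z)+1$ for every $z$ on $P$. Lengths are integers, so $(P,E(P))$ is punctual. Its weight is at most $2\beta$.

Suppose $j<J$. If $x$ is $\mu_{j+1}$-light, we are done by induction. Otherwise, let $y$ be the first $\mu_{j+1}$-heavy node of $P$. It is not a source, so it has a predecessor $x'$ on $P$, and $x'$ is $\mu_{j+1}$-light. Let $(C',B')$ be the punctual path to $x'$ given by induction, and set
$$B=B'\cup E(P)\cup E(M_{\mu_{j+1}}(y)).$$
Then $w(B)\le w(B')+5\beta$.

Consider the walk that follows $C'$ and then follows $P$ from $x'$ to $x$. Each of its nodes $z$ satisfies $d_B(z)\le\varphi(z)$. On $C'$ this holds by induction, and from $y$ onward it holds by Lemma 3.5. Any path to $x$ contained in this walk is therefore punctual together with $B$. This completes the induction.

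Every node $v$ is $\mu_0$-light. Indeed,
$$h\cdot \frac{w(M_h(v))}{\beta}\le\operatorname{mix}_h(M_h(v))\le\varphi(v)+h\le2h .$$
The case $j=0$ now gives the claimed weight.

It remains to compute the paths $M_\mu(x)$. For each node and each $\lambda\le nh$, dynamic programming gives a lightest walk to that node of length exactly $\lambda$. Among those of weight at most $3\beta$, take one minimizing $\operatorname{mix}_\mu$. It is a path, because lengths are positive. ∎

The factor $\log h$ cannot be avoided. Take a chain of $t$ links in which link $i$ offers a free edge of length $2^i+1$ and an edge of weight $\beta$ and length $1$. Here $h=\Theta(2^t)$, and a punctual path to the last node must buy all $t$ of the fast edges.

## 4 Punctual Separators

We now combine punctual paths into separators. Fix a $\beta$-bounded instance $I$ with graph $G$, together with the paths $C_v$ of Lemma 3.6. Let $\kappa=\lceil2\log(n+1)\rceil$.

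### 4.1 From Paths to a Forest

In a rooted forest, the *root path* of a node is the path from that node to the root of its tree.

**Lemma 4.1 (Untangling).** $G$ has a spanning forest rooted at $S$ in which the non-source nodes of each root path are covered by at most $\kappa$ of the paths $C_v$.

*Proof.* Let $N=|I|$. Order the $N$ paths $C_v$, for $v\notin S$, uniformly at random. The *rank* of a path is its position in this order. The *owner* of a non-source node $x$ is the path of smallest rank that contains $x$. The *parent* of $x$ is its predecessor on its owner.

When we follow parents, the rank of the owner never increases. While it stays the same, we move backward along one path. So we always reach a source, and the parents define a spanning forest rooted at $S$.

Fix a non-source node $v$. Let $\rho_1>\rho_2>\cdots$ be the ranks of the distinct owners met on its root path. Set $\rho_0=N+1$, and set $\rho_i=0$ if fewer than $i$ owners are met. We claim that $\mathbb E[\rho_{i+1}]\le\mathbb E[\rho_i]/2$.

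Fix $\rho\ge1$ and reveal the paths in positions $\rho,\dots,N$. A node has an owner of rank at least $\rho$ exactly when all paths through it have been revealed, and in that case its owner is known. So the revealed paths determine the root path of $v$ up to the first node $x$ that is a source or lies on an unrevealed path. In particular, they determine whether $\rho_i=\rho$.

Suppose that $\rho_i=\rho$. If $x$ is a source, then $\rho_{i+1}=0$. Otherwise, $\rho_{i+1}$ is at most the rank of any fixed unrevealed path through $x$. That rank is uniform in $\{1,\dots,\rho-1\}$, so it has mean $\rho/2$. This proves the claim.

Hence $\Pr[\rho_\kappa\ge1]\le(N+1)/2^\kappa\le1/(n+1)$. A union bound over the $N\le n$ nodes shows that some order works for all of them. ∎

### 4.2 From a Forest to a Separator

**Lemma 4.2 (Forest Separator).** There is a constant $c\ge1$ with the following property. Consider a node-weighted planar graph with a rooted spanning forest of $p$ trees. There are at most $c\sqrt p$ root paths whose deletion leaves components with at most half the total weight each.

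*Proof.* Ignore directions and parallel edges. The claim is trivial for fewer than three nodes. Otherwise, add edges until the graph is a triangulation. Let $K$ be the subgraph of the planar dual that contains every face and the dual of every *non-forest* edge.

We first bound the treewidth of $K$. A forest has no cycle, so $K$ is connected. Euler's formula gives $|E(K)|-|V(K)|=p-2$. Repeatedly delete nodes of degree $1$ and suppress nodes of degree $2$. This preserves planarity and the difference $|E|-|V|$. It also preserves the treewidth, unless that is at most $2$. We end with either a single node or a graph of minimum degree $3$, and the latter has at most $2(p-2)$ nodes. So $K$ has treewidth $O(\sqrt p)$.

Move the weight of each node onto one of its incident faces. There is a set $Z$ of $O(\sqrt p)$ faces such that each component of $K-Z$ has at most half the weight. Let $W$ be the union of the root paths of the corners of these faces. It consists of at most $3|Z|$ root paths.

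We claim that for each $v\notin W$, all faces at $v$ lie in one component of $K-Z$. We use induction from the leaves of the forest. No face at $v$ is in $Z$. No child of $v$ is in $W$, since $W$ is closed under taking parents. Two consecutive faces around $v$ share an edge at $v$, and there are three cases:

- If it is a non-forest edge, the two faces are adjacent in $K$.
- If it leads to a child, both faces are incident to that child, and induction applies.
- If it leads to the parent, we skip this pair. There is at most one such pair, so the other pairs already connect all faces around $v$.

This proves the claim. Adjacent nodes share a face. Hence each component left after deleting $W$ has all its faces, and so all its weight, in one component of $K-Z$. ∎

**Definition 4.3 (Punctual Separator).** For a set $Y$ of non-source nodes, let
$$W_Y=S\cup\bigcup_{y\in Y}V(C_y),\qquad B_Y=\bigcup_{y\in Y}B_y .$$
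We call $Y$ a *punctual separator* if every component of $G-W_Y$ has at most $|I|/2$ nodes.

**Lemma 4.4 (Punctual Separator Existence).** A $\beta$-bounded instance with $p$ sources has a punctual separator $Y$ with $|Y|\le c\kappa\sqrt p$. Moreover, every set $Y$ of non-source nodes satisfies:

1. **Light:** $w(B_Y)\le5\beta(\log h+2)\,|Y|$.
2. **On time:** $d_{B_Y}(x)\le\varphi(x)$ for all $x\in W_Y$.

*Proof.* Give each non-source node weight $1$ and each source weight $0$. Apply Lemma 4.2 to the forest of Lemma 4.1, and cover each resulting root path by at most $\kappa$ paths $C_y$. The two properties follow from Lemma 3.6. ∎

## 5 A $(1+\epsilon)$ Approximation Algorithm with No Length Slack

Each recursive step of our algorithm has two parts. It first makes the instance $\beta$-bounded for a small $\beta$, and then splits it along a punctual separator.

### 5.1 Cutting the Optimal Solution at Portals

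**Definition 5.1 (Portal Instance).** Let $\Pi$ be a set of edges of $I$, called *portals*. Let $\tau:\Pi\to\{0,\dots,h\}$ and $\beta>0$. The instance $I'=I[\Pi,\tau,\beta]$ is built in two steps.

1. **Detach.** For each portal $e=(u,v)$, replace the tail of $e$ by a new source. Give $e$ weight $0$ and length $\tau(e)+l(e)$. If $u$ is not a source, lower its deadline to $\min(D(u),\tau(e))$.
2. **Prune.** Delete all edges longer than $h$. Then delete every node that has no path to it of weight at most $\beta$ and length at most $h$. If a deleted node has a finite deadline, $I'$ is *rejected*.

The instance $I'$ is planar and has $|\Pi|$ more sources than $I$. It is $\beta$-bounded, because the prefixes of a path that saves a node from deletion save the other nodes of that path. We use primes for the weights, deadlines and distances of $I'$.

**Lemma 5.2 (Portals).**

1. If $I'$ is not rejected and $F$ is feasible for $I'$, then $F\cup\Pi$ is feasible for $I$.
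2. Let $I$ be feasible, let $s\ge1$ be an integer, and let $\beta\ge\mathrm{OPT}(I)/s$ be positive. There are $\Pi$ and $\tau$ with $|\Pi|\le s$ such that $I'$ is not rejected and has a feasible set $F$ with
$$w'(F)=\mathrm{OPT}(I)-w(\Pi)\qquad\text{and}\qquad\varphi(v)\le d'_F(v)\text{ for all nodes } v\text{ of } I'.$$

*Proof.* (1) We show that $d_{F\cup\Pi}(v)\le d'_F(v)$ for each non-source $v$ with $d'_F(v)<\infty$, by induction on $d'_F(v)$. Let $e$ be the last edge of a shortest path to $v$ in $I'$, and let $u$ be its tail in $I$.

If $e$ is not a portal, then $u$ is a source or $d'_F(u)<d'_F(v)$, and the claim follows. If $e$ is a portal, then $d'_F(v)=\tau(e)+l(e)$. Either $u$ is a source, or its new deadline gives $d'_F(u)\le\tau(e)<d'_F(v)$. In both cases $d_{F\cup\Pi}(u)\le\tau(e)$, and the claim follows again.

Deadlines were only lowered, and deleted nodes had no finite deadline. So $F\cup\Pi$ is feasible.

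(2) Let $F$ be an inclusion-minimal optimal solution. It is a forest directed away from the sources, and its leaves have finite deadlines. So $d_F(v)\le h$ on all its nodes.

Repeat the following on a working copy of $F$. If some directed path has weight more than $\beta$, choose one whose first edge $e$ is as deep as possible. Make $e$ a portal, and remove $e$ together with everything below it.

Each round removes weight more than $\beta$, so there are at most $s$ rounds. By the choice of $e$, every directed path in the subtree removed below $e$ has weight at most $\beta$. The same holds in the forest that remains at the end.

For each portal $e=(u,v)$, set $\tau(e)=d_F(u)$. After the detach step, $F$ reaches each of its nodes at the same time as before, now by a path of weight at most $\beta$. Hence $F$ meets the new deadlines and survives pruning, and $\varphi\le d'_F$. The portals now have weight $0$, which gives the formula for $w'(F)$. ∎

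### 5.2 Splitting Along a Separator

**Definition 5.3 (Subinstances).** Let $I$ be $\beta$-bounded, let $Y$ be a set of non-source nodes, and let $R$ be a component of $G-W_Y$. The instance $I_R$ is built as follows.

1. **Sources.** Contract each component of the graph $\big(W_Y,\bigcup_{y\in Y}E(C_y)\big)$ into one source. The non-source nodes are those of $R$, with their deadlines unchanged.
2. **Edges.** Keep exactly the edges whose head is in $R$. An edge $(x,v)$ with $x\in W_Y$ gets length $d_{B_Y}(x)+l(x,v)$. All other lengths and all weights are unchanged.

The graph of $I_R$ is a minor of $G$, so it is planar. Every contracted component contains a source, so $I_R$ has no more sources than $I$. We call $Y$ *valid* if $d_{B_Y}(x)\le D(x)$ for all $x\in W_Y\setminus S$.

**Lemma 5.4 (Splitting).**

1. If $Y$ is valid and $F_R$ is feasible for $I_R$ for every $R$, then $B_Y\cup\bigcup_RF_R$ is feasible for $I$.
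2. Suppose $F$ is feasible for $I$ and $\varphi(v)\le d_F(v)$ for all $v$. Then every $Y$ is valid, and $\sum_R\mathrm{OPT}(I_R)\le w(F)$.

*Proof.* (1) Validity handles the nodes of $W_Y$. A path in $I_R$ starts with an edge leaving some $x\in W_Y$. Prepending a shortest path to $x$ in $B_Y$ gives a walk in $I$ of the same length.

(2) For $x\in W_Y$, Lemma 4.4 gives $d_{B_Y}(x)\le\varphi(x)\le d_F(x)$. In particular, $Y$ is valid.

Let $F_R$ consist of the edges of $F$ whose head is in $R$. These sets are disjoint, so it suffices to show that $F_R$ is feasible for $I_R$. Let $v\in R$ have a finite deadline. Take a shortest path to $v$ in $F$, and let $x$ be its last node in $W_Y$. After $x$, the path stays in $R$. In $I_R$, the part starting at $x$ has length
$$d_{B_Y}(x)+d_F(v)-d_F(x)\le d_F(v)\le D(v).\qquad∎$$

### 5.3 Algorithm Description and Analysis

We use the parameters
$$\Delta=\lfloor\log n\rfloor+1,\qquad s=\left\lceil\frac{200\,c^2\kappa^2\Delta^3(\log h+2)^2}{\epsilon^2}\right\rceil,\qquad q=c\kappa\sqrt{2s\Delta}.$$
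Here $\Delta$ bounds the recursion depth, $s$ the number of portals per call, and $q$ the size of a separator. Note that $q\le s$.

> **Algorithm 1:** $\textsc{Solve}(I)$
>
> 1. If the edges of weight $0$ are feasible for $I$, return them.
> 2. Try every $\beta\in\{2^jw(e)/s: w(e)>0,\ 0\le j\le\lceil\log n\rceil\}$, every set $\Pi$ of at most $s$ edges, and every $\tau:\Pi\to\{0,\dots,h\}$. If $I'=I[\Pi,\tau,\beta]$ is not rejected:
>    1. Compute the punctual paths of $I'$ using Lemma 3.6.
>    2. For every valid punctual separator $Y$ of $I'$ with $|Y|\le q$, call $\textsc{Solve}(I'_R)$ for each component $R$. If no call fails, record the union of $\Pi$, $B_Y$ and the returned sets.
> 3. Return the lightest recorded set, or fail if there is none.

**Lemma 5.5 (Runtime).** Algorithm 1 runs in time $(nh)^{O(s\Delta)}$.

*Proof.* Every instance has at most $6n$ edges. So one call tries $(nh)^{O(s)}$ tuples $(\beta,\Pi,\tau,Y)$. Each tuple takes time $\operatorname{poly}(n,h,s)$ and makes at most $n$ recursive calls. The size halves in every recursive call, and an instance of size $0$ returns in step 1. So the recursion has depth at most $\Delta$. ∎

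**Lemma 5.6 (Everything).** Every set returned by Algorithm 1 is feasible. Suppose further that $0\le i\le\Delta$, and that $I$ is feasible, has size at most $n/2^i$ and has at most $1+si$ sources. Then $\textsc{Solve}(I)$ returns a set of weight at most
$$\left(1+\epsilon\cdot\frac{\Delta-i}{\Delta}\right)\mathrm{OPT}(I).$$

*Proof.* Feasibility follows by induction from the first parts of Lemmas 5.2 and 5.4.

For the weight we use downward induction on $i$. Write $\mathrm{OPT}=\mathrm{OPT}(I)$. If $\mathrm{OPT}=0$, then step 1 returns an optimal solution. This covers $i=\Delta$, where $|I|=0$. So assume that $\mathrm{OPT}>0$ and $i<\Delta$.

A minimal optimal solution has at most $n$ edges, so $\mathrm{OPT}$ is within a factor $n$ of the weight of its heaviest edge. Hence the algorithm tries some $\beta$ with
$$\mathrm{OPT}/s\le\beta\le2\,\mathrm{OPT}/s.$$
For this $\beta$, take $\Pi$, $\tau$ and $F$ from Lemma 5.2(2).

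The instance $I'$ has at most $1+s(i+1)\le2s\Delta$ sources. By Lemma 4.4 it has a punctual separator $Y$ with $|Y|\le q$. By Lemma 5.4(2), this $Y$ is valid, so the algorithm tries it. The same lemma gives
$$\sum_R\mathrm{OPT}(I'_R)\le\mathrm{OPT}-w(\Pi).$$
By Lemma 4.4 and our choice of $s$,
$$w'(B_Y)\le5\beta(\log h+2)\,q\le10c\kappa(\log h+2)\sqrt{\frac{2\Delta}{s}}\cdot\mathrm{OPT}\le\frac{\epsilon}{\Delta}\cdot\mathrm{OPT}.$$

Each $I'_R$ satisfies the hypothesis of the lemma for $i+1$. The set recorded for this tuple therefore has weight at most
$$w(\Pi)+\frac\epsilon\Delta\cdot\mathrm{OPT}+\left(1+\epsilon\cdot\frac{\Delta-i-1}{\Delta}\right)\big(\mathrm{OPT}-w(\Pi)\big)\le\left(1+\epsilon\cdot\frac{\Delta-i}{\Delta}\right)\mathrm{OPT}.\qquad∎$$

*Proof of Theorems 1.1 and 1.2.* Apply Lemma 5.6 with $i=0$. We have $s\Delta=O(\log^6n\cdot\log^2h/\epsilon^2)$. In terms of the original length bound, Lemma 5.5 then gives time $2^{O(\log^9(nh)/\epsilon^2)}$. This proves Theorem 1.2.

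For Theorem 1.1, replace each edge by two opposite edges and give every node other than $r$ the deadline $h$. Orienting an optimal tree away from $r$ gives a directed solution of the same weight. Conversely, forget the directions in our output and return its shortest path tree from $r$ under $l$. This increases neither the weight nor any distance from $r$. ∎

## Appendix A: Variants of Our Algorithm

In Sections A.1 and A.3, all terminals have the same deadline $h$.

### A.1 Arbitrarily Large Lengths

**Theorem A.1.** For $\epsilon,\delta\in(0,1)$ and any $h$, planar length-constrained directed Steiner tree has a $(1+\epsilon)$-approximation with slack $1+\delta$ that runs in time $2^{O(\log^9(n/\delta)/\epsilon^2)}$.

*Proof.* Set $\hat l(e)=\lfloor nl(e)/(\delta h)\rfloor+1$ and $\hat h=\lfloor n/\delta\rfloor+n$. Every path with $l(P)\le h$ has $\hat l(P)\le\hat h$. Conversely, $\hat l(P)\le\sigma\hat h$ implies $l(P)\le\sigma(1+\delta)h$. Apply Theorem 1.2 to $\hat l$ and $\hat h$. ∎

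### A.2 Bounded Diameter

**Theorem A.2.** In undirected planar graphs, the lightest spanning or Steiner tree of diameter at most $h$ has a $(1+\epsilon)$-approximation with no slack that runs in time $2^{O(\log^9(nh)/\epsilon^2)}$.

*Proof.* Assume that the optimal tree has an edge, and double all lengths. The midpoint of a longest path of this tree is within distance $h$ of all its nodes. It lies at an integer position on some edge $e=uv$.

Guess $e$ and this position, and buy $e$. Subdivide $e$ at the position by a new root, giving both halves weight $0$. The resulting rooted instance with bound $h$ has optimum at most $\mathrm{OPT}-w(e)$. Solve it using Theorem 1.2 and take a shortest path tree. Finally remove the new root, restoring $e$ if both halves were used. The result has diameter at most $2h$ in the doubled lengths. ∎

### A.3 A Polynomial Time Algorithm

With a single source, three punctual paths already form a separator.

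**Lemma A.3.** A $\beta$-bounded instance with one source has a punctual separator of size at most $3$.

*Proof.* Suppose not. Triangulate the underlying simple graph, and let $C_v$ be the trivial path when $v$ is the source. For every set $X$ of at most three nodes, deleting the paths $C_x$ with $x\in X$ leaves a unique component $\mathrm{big}(X)$ with more than $|I|/2$ nodes.

For an edge $e=uv$, the mod $2$ sum of $C_u$, $e$ and $C_v$ is the boundary of a unique set $A_e$ of inner faces. This boundary avoids $\mathrm{big}(\{u,v\})$. So either all faces at nodes of that component lie in $A_e$, or none do. Set $\chi(e)=1$ in the first case and $\chi(e)=0$ in the second.

Consider a face $f$ with corner set $X$. The mod $2$ sum of the sets $A_e$ over its three edges is $\{f\}$ if $f$ is an inner face. It is the set of all inner faces if $f$ is the outer face. Take a face at a node of $\mathrm{big}(X)$. It differs from $f$, and it lies in $A_e$ exactly when $\chi(e)=1$. So $\chi$ sums to $0$ modulo $2$ around each inner face and to $1$ around the outer face. Summing over all faces counts each edge twice, which is a contradiction. ∎

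**Theorem A.4.** For $\delta\in(0,1)$, planar length-constrained directed Steiner tree has an $O(\log n\cdot\log(\log n/\delta))$-approximation with slack $1+\delta$ that runs in time $\operatorname{poly}(n,1/\delta)$.

*Proof.* Round the lengths as in Theorem A.1. Guess the heaviest weight $w^*$ in an optimal solution; the case $w^*=0$ is trivial. Delete all heavier edges, and round the weights down to multiples of $w^*/n$. On a tree this changes the weight by at most $\mathrm{OPT}$. After rescaling, the weights are integers at most $n$.

Let $\gamma=\delta h/\Delta$. Use $2h$ in place of $h$ in Sections 3 and 5, and stop the induction of Lemma 3.6 at the first $\mu_j\le\gamma$. By Lemma 3.4, we get paths of weight $O(\beta\log(2\Delta/\delta))$ that are late by at most $\gamma$. Lemma 5.4 continues to hold for these paths if we first raise all deadlines by $\gamma$.

We follow the recursion of [FM23], starting from $\beta=n^2$. A call $(I,\beta)$ returns the edges of weight $0$ if they are feasible. Otherwise it fails if $\beta<1$. In the remaining case it returns the lighter of the following two candidates, and fails if neither exists.

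- The output of the call $(I,\beta/2)$.
- The output of one separator step. Prune as in Definition 5.1, with no portals. Find a separator $Y$ of size at most $3$ by trying all triples. Raise the deadlines by $\gamma$ and check that $Y$ is valid. Buy $B_Y$ and call $(I_R,\beta)$ for every $R$.

Every instance has one source. A call on a nonempty instance is determined by one of its non-source nodes and a sequence of $O(\log n)$ binary choices. So there are polynomially many calls. Deadlines rise by at most $\Delta\gamma=\delta h$ in total.

Suppose that $\beta\ge\mathrm{OPT}(I)\ge1$. Through the first candidate, the algorithm reaches a value with $\mathrm{OPT}(I)\le\beta<2\,\mathrm{OPT}(I)$. For this value, a minimal optimal solution $F$ survives pruning and satisfies $\varphi\le d_F$. The separator costs $O(\log(2\Delta/\delta))\cdot\mathrm{OPT}(I)$, and $\sum_R\mathrm{OPT}(I_R)\le\mathrm{OPT}(I)\le\beta$.

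Induction over the $\Delta$ levels gives the stated ratio. We finish by taking a shortest path tree. The total slack is $(1+\delta)^2$, so it suffices to run the algorithm with $\delta/3$. ∎
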